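# Generators for the second homology of graph configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van der Holst, Norine and Thomas found generators for the second homology of the configuration space of two points on a graph. We extend their theorem to any number of points, ordered or unordered, on any graph. This proves the universal finite generation conjecture of Knudsen and Ramos in degree two, and answers in degree two a question of An and Knudsen on non-planar graphs. The method also disproves the conjecture that ordered configuration spaces of graphs have torsion-free homology.

## 1. Introduction

Graphs are finite and may have loops and parallel edges. Homology is integral. We write $F_nG$ and $B_nG$ for the ordered and unordered configuration spaces of $n$ points on $G$. The graph $\Theta_d$ has two vertices joined by $d$ edges.

A class is *carried by* a graph $X$ if it lies in the image of the map induced by a topological embedding $X\to G$. A *product class* is the image of $\alpha\times\beta$, where $\alpha$ and $\beta$ are degree-one classes of configuration spaces of two disjoint, possibly disconnected, topological subgraphs.

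### Known results

The group $H_2(F_2G)\subseteq H_1(G)^{\otimes2}$ is the group of 2-cycles of [HNT]. That paper defines *Kuratowski classes* on $K_5$ and $K_{3,3}$. It also defines *quad classes* on four graphs, obtained from two copies of $K_{2,3}$ by joining their degree-2 vertices in pairs with three disjoint, possibly trivial, paths.

**Theorem 0** (van der Holst–Norine–Thomas [HNT, Theorems 1.1 and 1.2]).

(a) *$H_2(F_2G)$ is generated by products of two disjoint cycles, Kuratowski classes and quad classes.*

(b) *$H_2(B_2G)$ is generated by the images of such products and of quad classes.*

Part (b) is their theorem on skew-symmetric 2-cycles, which the transfer identifies with $H_2(B_2G)$. For more particles, the following was known.

- Chettih and Lütgehetmann [CL] showed that $H_1(F_nG)$ is generated by classes in which some particles move on a circle, a star or an H-shaped tree while the others stand still. Products generate the homology for trees with loops, but do not generate $H_2(F_3\Theta_4)$.
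- An and Knudsen [AK] treated the unordered case for **planar** graphs. They showed that $\bigoplus_nH_2(B_nG)$ is generated under edge stabilization by product classes and *theta classes*, the images of a generator of $H_2(B_3\Theta_4)\cong\mathbb Z$. They asked which further generators non-planar graphs require.
- Knudsen and Ramos [KR] conjectured that, for fixed $i$ and $n$, finitely many graphs carry generators of $H_i(F_nG)$ for all $G$. They proved this for cographs. They also deduced it in general from two other conjectures, one of which Ai and Shi [AS] have since disproved.
- Hainaut, Knudsen and Wawrykow [HKW] found asymptotic generators as $n\to\infty$. They record the folklore conjecture that $H_*(F_nG)$ is torsion-free. An [An] found torsion of every order in the unordered case, and notes that none was known in the ordered case.

### New results

A *template* is a graph of one of three kinds.

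- The *triangle*.
- A *cone*. Take a tree with $d$ leaves, $3\le d\le6$, and no vertex of degree 2. Subdivide some (possibly none) of its leaf edges once, and identify all the leaves to one vertex, the *apex*.
- A *necklace*. In a 4-cycle, replace each of two opposite edges by a *bead*. A bead is either three parallel edges, or an edge in parallel with a path of length two.

For a template $\Lambda$, form $\hat\Lambda$ by attaching a pendant edge at each vertex of degree 2. There are finitely many such graphs, and all are planar.

Let $X$ be a Kuratowski or quad graph, $\kappa$ one of its Kuratowski or quad classes, and $i<j\le n$. We show that some $\kappa^{ij}\in H_2(F_nX)$ projects to $\kappa$ on the pair $(i,j)$ and to zero on all other pairs. Fix any such *lift*.

**Theorem A.** *For every connected graph $G$ and every $n\ge2$, the group $H_2(F_nG)$ is generated by*

1. *product classes;*
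2. *images of the lifts $\kappa^{ij}$ under topological embeddings;*
3. *classes carried by the graphs $\hat\Lambda$, for templates $\Lambda$.*

For $n=2$ the third family is redundant, and this is Theorem 0(a). In general it is necessary. Section 7 shows that the triangle cannot be omitted and that the bound $d\le6$ is sharp.

**Corollary B.** *There is a finite list of graphs such that, for all $G$ and $n$, the group $H_2(F_nG)$ is generated by classes carried by the disjoint union of a listed graph and isolated points. In particular, the Knudsen–Ramos conjecture holds for $i=2$ and every $n$.*

**Theorem C.** *For every connected graph $G$, the group $\bigoplus_nH_2(B_nG)$ is generated under edge stabilization by product classes, theta classes and images of quad classes.*

**Theorem D.** *$H_3(F_5K_{10,5})$ has a direct summand $\mathbb Z/3$.*

Theorem 0 is an input to Theorems A and C. We compare $F_nG$ with a space in which particles may collide at vertices. Such "sinks" come from [CL], and cutting at bivalent vertices follows [ADK, HKW].

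## 2. An exact sequence

### The chain model

Let $U$ be free abelian on $r$ letters, with tensor algebra $T$ and symmetric algebra $C$. The reduced Świątkowski complex of a graph $X$ without isolated vertices is
$$\mathrm{Sw}(X)=\bigotimes_{\text{edges}}T\ \otimes\bigotimes_{\text{vertices }v}(\mathbb Z\oplus U\otimes O_v).$$
Here $O_v$ is spanned by the differences of half-edges at $v$, and $U\otimes O_v$ has degree one. A word on an edge lists the particles on it in order. The generator $x\otimes(h-h')$ is a particle crossing $v$. Its boundary is the insertion of $x$ at the end $h$, minus its insertion at the end $h'$.

Everything below is multigraded by the letters, and *weight* means the total number of letters. We use the following standard facts [Św, CL, ADK]; see also [HKW, §3].

- For $r=n$, the part of multidegree $(1,\dots,1)$ computes $H_*(F_nX)$.
- For $r=1$, the complex computes $\bigoplus_nH_*(B_nX)$, and edge stabilization is multiplication on an edge.
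- These identifications are natural for inclusions of subgraphs and for smoothing bivalent vertices.

Let $G$ be connected. If it has no *essential* vertex (one of degree at least 3), the second homology groups vanish. Otherwise, suppress its bivalent vertices. The *core* $\Gamma$ of $G$ consists of the essential vertices and the edges joining distinct essential vertices. Write $\delta(v)$ for the set of edges of $\Gamma$ at $v$.

Cut $G$ at the midpoints of the edges of $\Gamma$. This leaves one piece $Y_v$ for each vertex $v$ of $\Gamma$. The complex $M_v=\mathrm{Sw}(Y_v)$ lies in degrees 0 and 1. It is free over $T^{\otimes\delta(v)}$, which acts by inserting letters at the cut ends. Particles can be reordered at an essential vertex, so $H_0M_v=C$. Put
$$J_v=\ker(M_v\to C),\qquad \Omega_v=H_1M_v.$$
Then $\Omega_v$, placed in degree one, is a quasi-isomorphic subcomplex of $J_v$.

### Gluing

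Let $\Delta$ be a loopless graph with oriented edges. For each vertex $v$, let $X_v$ be a nonnegatively graded complex of $T^{\otimes\delta(v)}$-modules, free over $\mathbb Z$. Define
$$\langle X\rangle_\Delta=\bigotimes_vX_v\otimes\bigotimes_e(\mathbb Z\oplus Ue).$$
The generator $xe$ has degree one. Its boundary is the action of $x$ at the head of $e$ minus its action at the tail.

This construction is exact in each $X_v$ and can be performed in stages. We write $\langle X,X'\rangle$ or $\langle X,X',X''\rangle$ for complexes glued along the edges between them.

**Lemma 2.1.**

(a) *Suppose $H_iX_v=0$ for $i<a_v$, and put $a=\sum a_v$. Then $H_i\langle X\rangle=0$ for $i<a$, and $H_a\langle X\rangle$ is generated by tensor products of $a_v$-cycles.*

(b) *Suppose every edge meets $v$, $X_v=M_v$, and all other $X_w$ lie in degree zero. Then $H_i\langle X\rangle=0$ for $i\ge2$.*

*Proof.* (a) Filter by the number of factors $Ue$ and apply the Künneth theorem.

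(b) Since $M_v$ is a two-term free complex, it suffices to show that $X_v=T^{\otimes\delta(v)}$ gives homology only in degree zero. Filter by the total weight of the other $X_w$. The associated graded complex is the tensor product of a free abelian group with copies of the split injection $U\otimes T\to T$. ∎

For a subgraph $\Delta\subseteq\Gamma$, put
$$S(\Delta)=\langle M\rangle_\Delta,\qquad P(\Delta)=\langle C\rangle_\Delta.$$
Thus $S(\Delta)$ is the Świątkowski complex of the graph $G_\Delta$ obtained by regluing the pieces along $\Delta$. In particular, $S=S(\Gamma)$ is the complex of a subdivision of $G$. If $\Delta$ and $\Delta'$ are vertex-disjoint, tensor products of 1-cycles of $S(\Delta)$ and $S(\Delta')$ are sums of product classes.

The maps $M_v\to C$ induce a surjection $\varepsilon:S(\Delta)\to P(\Delta)$. Its kernel has a filtration whose quotients are gluings with $J_v$ at a nonempty set of vertices and $C$ elsewhere. By Lemma 2.1(a),
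$$\varepsilon\text{ is bijective on }H_0\text{ and surjective on }H_1.\tag{1}$$
For connected $\Delta$, both groups $H_0$ equal $C$.

**Lemma 2.2.** *Suppose $\Gamma=\Gamma_1\cup\Gamma_2$, where the $\Gamma_i$ are connected and meet only in a vertex $v$. Then $H_2S$ is generated by product classes and the images of $H_2S(\Gamma_1)$ and $H_2S(\Gamma_2)$.*

*Proof.* Put $X_i=S(\Gamma_i-v)$ and $X_i'=\ker(X_i\to H_0X_i)$. Inside $S=\langle X_1,M_v,X_2\rangle$, consider
$$S_1=\langle X_1',M_v,X_2\rangle,\qquad S_2=\langle X_1,M_v,X_2'\rangle.$$
Lemma 2.1 gives $H_2(S/(S_1+S_2))=0$ and $H_1(S_1\cap S_2)=0$. So $H_2S_1\oplus H_2S_2\to H_2S$ is onto.

Write $S_1=\langle X_1',Z\rangle$ with $Z=S(\Gamma_2)$. The inclusion $M_v\subset Z$ is an isomorphism on $H_0$. Hence $H_0(Z/M_v)=0$, and $H_1Z\to H_1(Z/M_v)$ is onto. By Lemma 2.1(a), $H_2\langle X_1',Z/M_v\rangle$ is generated by images of product classes of $S_1$.

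So $H_2S_1$ is generated by product classes and classes from $\langle X_1',M_v\rangle\subset S(\Gamma_1)$. The case of $S_2$ is symmetric. ∎

The core of $G_{\Gamma_i}$ is $\Gamma_i$, and our generating families are preserved by embeddings. Also $H_2S=0$ if $\Gamma$ is a single vertex. By induction, in proving Theorems A and C **we may assume that $\Gamma$ has at least two vertices and no cut vertex.**

### The sequence

Write $\Theta_D$ for the theta graph with edge set $D$. Contracting the connected graph $\Gamma-v$ gives $\Theta_v:=\Theta_{\delta(v)}$ and a chain map $\rho_v:P(\Gamma)\to P(\Theta_v)$. Let $\Pi\subseteq H_2S$ be generated by the product classes $\omega\otimes\beta$, where $\omega\in\Omega_v$ and $\beta$ is a 1-cycle of $S(\Gamma-v)$.

**Proposition 2.3.** *There is an exact sequence*
$$H_3P(\Gamma)\xrightarrow{\rho}\bigoplus_vH_3P(\Theta_v)\xrightarrow{\theta}H_2S/\Pi\xrightarrow{\varepsilon}H_2P(\Gamma)\xrightarrow{\rho}\bigoplus_vH_2P(\Theta_v).$$

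*Proof.* Let $J=\ker(S\to P(\Gamma))$. Consider the surjections
$$J\longrightarrow\bigoplus_v\langle J_v,P(\Gamma-v)\rangle\longrightarrow\bigoplus_v\langle J_v,C\rangle.$$
The first kernel is filtered by gluings with at least two factors $J_v$. The second kernel is the sum of the complexes $\langle J_v,\ker(P(\Gamma-v)\to C)\rangle$.

By Lemma 2.1(a), neither kernel has homology below degree two. By the same lemma and (1), their second homology groups are generated by cycles of the form $\omega\otimes\beta$ and by images of such cycles, respectively. It follows that
$$H_1J\cong\bigoplus_vH_1\langle J_v,C\rangle,$$
and that $H_2J\to\bigoplus_vH_2\langle J_v,C\rangle$ is onto, with kernel generated by the cycles $\omega\otimes\beta$.

Apply Lemma 2.1(b) to the middle term of
$$0\to\langle J_v,C\rangle\to\langle M_v,C\rangle\to P(\Theta_v)\to0.$$
The connecting maps give $H_3P(\Theta_v)\cong H_2\langle J_v,C\rangle$ and $H_2P(\Theta_v)\hookrightarrow H_1\langle J_v,C\rangle$. Substitute these into the long exact sequence of $J\to S\to P(\Gamma)$, using naturality of connecting maps. ∎

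We write $L(\Gamma)\subseteq H_2P(\Gamma)$ for $\ker\rho=\operatorname{im}\varepsilon$.

### Embeddings

An *embedding* $\iota:\Lambda\to\Gamma$ sends vertices to distinct vertices and edges to paths, and identifies a subdivision of $\Lambda$ with a subgraph. If $\Lambda$ is a template, $\iota$ extends to $\hat\Lambda\to G$, because every vertex of $\Gamma$ is essential in $G$. The core of $\hat\Lambda$ is $\Lambda$.

The induced map on $S$ sends $xe$ to the chain moving $x$ along $\iota(e)$. The induced map on $P$ sends $xe$ to the signed sum of the $xf$, for $f$ in that path. These maps commute with $\varepsilon$.

They also commute with $\theta$. Indeed, the subcomplex $\langle\Omega_v,S(\Gamma-v)\rangle$ of $J$ surjects in homology onto $H_2\langle J_v,C\rangle$ by Lemma 2.1(a), and it maps to zero in the other summands. So the $v$-component of $\theta$ can be computed in this subcomplex, and embeddings respect these subcomplexes.

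We will use the following construction. Let $D\subseteq\delta(v)$ consist either of two non-parallel edges or of between three and six edges. Add a minimal subtree of $\Gamma-v$ containing their other ends, and suppress the bivalent vertices not incident with $D$. The result is an embedded template $\Lambda_D$. It is a triangle if $|D|=2$, and a cone with apex $v$ otherwise. Contracting $\Lambda_D-v$ gives $\Theta_D$.

## 3. Proof of Theorem C

Take $r=1$, so that $T=C=\mathbb Z[x]$. Then $P(\Gamma)$ is a Koszul complex. Change the edge basis to the edges of a spanning tree together with its fundamental cycles. This gives a natural isomorphism
$$H_kP(\Gamma)\cong\mathbb Z[x]\otimes\textstyle\bigwedge^kH_1(\Gamma).$$
The same holds for $\Theta_v$. Proposition 2.3 is compatible with edge stabilization, with every edge acting on these groups as $x$.

Hence $L(\Gamma)$ is generated over $\mathbb Z[x]$ in weight two. So $H_2S$ is generated under stabilization by $H_2(B_2G)$, by $\Pi$, and by representatives of the image of $\theta$. Theorem 0(b) handles $H_2(B_2G)$.

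The module $H_3P(\Theta_v)$ is generated by the classes
$$\zeta=(e_1-e_0)\wedge(e_2-e_0)\wedge(e_3-e_0),\qquad D=\{e_0,\dots,e_3\}\subseteq\delta(v).$$
Let $\Lambda$ be $\Lambda_D$ with all bivalent vertices suppressed. If $\Lambda=\Theta_4$, then $\theta(\zeta)$ is represented by a multiple of a theta class.

Otherwise $\Lambda$ has two vertices $w\ne v$, both of degree three, so $\bigwedge^3H_1(\Theta_w)=0$. Then $\zeta$ is the image under $\rho$ of a generator of $\bigwedge^3H_1(\Lambda)$, and $\theta(\zeta)=0$. ∎

## 4. The vertex terms in the ordered case

From now on $r=n$, and we use only multidegrees given by sets $I\subseteq[n]$ of labels. In multidegree $I$, the complex $P(\Gamma)$ is the subcomplex of the cellular chains of $\Gamma^I$ spanned by the **cells in which no edge is repeated**.

Let $\mathcal N\subseteq H_2(F_nG)$ be generated by families 1 and 3 of Theorem A. It contains $\Pi$.

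The *chessboard complex* $\mathrm{Ch}(I,D)$ is the simplicial complex of partial matchings between $I$ and $D$. Orient the edges of $\Theta_D$ from $v$ to $w$, and use $v$ and $w-v$ as a basis of its 0-chains. Then $P(\Theta_D)$ splits according to the set $I$ of labels not assigned $v$. Each summand is the shifted augmented chain complex of $\mathrm{Ch}(I,D)$. So in multidegree $[n]$,
$$H_kP(\Theta_D)\cong\bigoplus_{I\subseteq[n]}\tilde H_{k-1}\mathrm{Ch}(I,D).\tag{2}$$

Give each element of a finite set $D$ a positive integer *capacity*. Call $y:D^k\to\mathbb Z$ *admissible* if it sums to zero in each variable, and no tuple in its support uses an element more often than its capacity.

**Lemma 4.1.** *Every admissible function on $D^k$ is a sum of admissible functions that each use at most $2k$ elements of $D$.*

*Proof.* We use induction on $k$. The cases $k=0$ and $|D|\le2k$ are trivial. Fix $D_0\subset D$ of size $2k-1$. Choose a tuple in the support with the largest number $j$ of entries outside $D_0$. If $j=0$, we are done.

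Otherwise, say these entries are $a_1,\dots,a_j$, in the first $j$ positions. The function $y(a_1,\dots,a_j,\cdot)$ is admissible and supported on $D_0^{k-j}$. By induction it is a sum of admissible functions $y'$, each using at most $2(k-j)$ elements of $D_0$.

Each $y'$ leaves at least $2j-1\ge j$ elements of $D_0$ unused. Choose distinct unused elements $b_1,\dots,b_j$ and subtract
$$(a_1-b_1)\otimes\dots\otimes(a_j-b_j)\otimes y'.$$
These functions are admissible and use at most $2k$ elements. Subtracting them clears $y(a_1,\dots,a_j,\cdot)$, and otherwise changes only tuples with fewer than $j$ entries outside $D_0$. Repeating this proves the lemma. ∎

**Proposition 4.2.** *The image of $\theta$ lies in $\mathcal N/\Pi$.*

*Proof.* We claim that $H_3P(\Theta_v)$ is generated by classes from subgraphs $\Theta_D$ with $3\le|D|\le6$. This is clear if $|\delta(v)|\le6$, so assume $|\delta(v)|\ge7$ and use (2).

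By [BLVZ], $\mathrm{Ch}(I,D)$ is $(\nu-2)$-connected, where
$$\nu=\min\{|I|,\ |D|,\ \lfloor(|I|+|D|+1)/3\rfloor\}.$$
So the summands with $|I|\ge4$ vanish. Those with $|I|\le2$ vanish by dimension. For $|I|=3$, the 2-cycles are the admissible functions with all capacities 1, and Lemma 4.1 proves the claim.

By naturality, $\theta$ sends a class from $\Theta_D$ to a class carried by $\hat\Lambda_D$. ∎

## 5. Three particles

In this section $\Gamma$ is any connected loopless graph with at least two edges and no cut vertex. A *circulation* is a 1-cycle of $\Gamma$. Put $W_v=H_1(\Theta_v)$. This is the group of integer flows on $\delta(v)$ that are conserved at $v$. We reorient edges whenever convenient.

For a chain $c$ of $\Gamma$, write $c_i$ for that chain in coordinate $i$. Juxtaposition denotes the graded commutative cross product. Put
$$h_e^{ij}=\partial(e_ie_j).$$
This is a 1-cycle of $P(\Gamma)$.

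A 3-chain $b$ of $\Gamma^3$ is a function on triples of edges. Its *slices* at $e$ are $b(\cdot,e,e)$, $b(e,\cdot,e)$ and $b(e,e,\cdot)$. We have $\partial b\in P(\Gamma)$ exactly when all slices are circulations. In that case we call $[\partial b]\in H_2P(\Gamma)$ a *triple class*. It depends only on the slices.

**Proposition 5.1.** *Every triple class in $L(\Gamma)$ is a sum of classes of two kinds:*

(i) *$[h_e^{ij}Z_k]$, where $Z$ is a circulation avoiding both ends of $e$;*

(ii) *$\iota\xi$, where $\iota:\Lambda\to\Gamma$ embeds a template and $\xi\in L(\Lambda)$ is a triple class.*

To prove this, define a *system* to be a family $z=(z_v)$, with $z_v\in W_v^{\otimes3}$, satisfying the following condition.

> For each edge $e=uw$, each slice of $z_u$ at $e$ and the corresponding slice of $z_w$ at $e$ are restrictions of one circulation on $\Gamma$.

In particular $z_u(e,e,e)=z_w(e,e,e)$. The chosen circulations are the slices of a 3-chain $b$, so they define a triple class.

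The classes obtained in this way are exactly the triple classes in $L(\Gamma)$. Indeed, $\rho_v[\partial b]=0$ means that the restriction of $b$ to $\delta(v)^3$ can be changed on triples of distinct edges to a 3-cycle of $\Theta_v^3$, that is, to an element of $W_v^{\otimes3}$. A system determines its class modulo classes of kind (i), since two choices of a circulation agree at both ends of $e$.

A system is *global* if it is the restriction of an element of $H_1(\Gamma)^{\otimes3}$. It then represents zero.

Systems push forward along embeddings, compatibly with their classes. At the image of a vertex, extend by zero. At an interior vertex of the path $\iota(e)$, where $e=uw$, take $z_u(e,e,e)$ times the tensor cube of the unit flow along the path. Elsewhere take zero. For every edge of $\iota(e)$, the required circulations are the images of those for $e$.

Proposition 5.1 therefore follows from the next lemma.

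**Lemma 5.2.** *Every system is a sum of a global system and pushforwards of systems on templates.*

*Proof.* We use induction on the number of edges. A *branch* of a pair $\{u,w\}$ is either an edge $uw$, or a component of $\Gamma-u-w$ together with its edges to $u$ and $w$. Every branch contains a $u$–$w$ path.

**Case 1: every branch of some pair $\{u,w\}$ has at most two edges.**

The branches are then paths of length one or two, and a circulation is determined by its restriction at $u$ or at $w$. Subtract a global system to make $z_w=0$.

The system condition now says that $z$ vanishes at the middle vertices and that $z_u$ is admissible, where the capacity of a branch is its length. By Lemma 4.1, $z$ is a sum of such systems, each on at most six branches. Those on at most two branches are zero. The union of three to six branches is a cone.

**Case 2: some pair $\{u,w\}$ has a branch $\Gamma_1$ with at least three edges, and the union $\Gamma_2$ of the other branches has at least two edges.**

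The blocks of each $\Gamma_i$ form a chain from $u$ to $w$, so together they form a cyclic chain. Fix a direction around it. At a *joint* $a$ between consecutive blocks, let $\varphi:W_a\to\mathbb Z$ be the net flow from one block to the next. Put $\lambda_a=\varphi^{\otimes3}(z_a)$.

*Step 1: we may assume $\lambda_u=\lambda_w=0$.*

Suppose a block with joints $a,a'$ has at most two edges. Every triple of its edges repeats an edge, so $z_a$ and $z_{a'}$ agree on these triples. Hence $\lambda_a=\lambda_{a'}$.

So if $\lambda_u\ne\lambda_w$, each $\Gamma_i$ has a block with at least three edges. Such a block contains a subdivided bead between its joints. Indeed, if it has two vertices, it has three parallel edges. Otherwise it has two internally disjoint paths between its joints, one of length at least two.

Join the two beads through the other blocks by a path containing $u$ and a path containing $w$. This embeds a template $\Lambda$, which is a necklace, or a cone if a connecting path is trivial.

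Choose cycles $Z^1,Z^2,Z^3$ going once around $\Lambda$ in the fixed direction. In a bead of three parallel edges they use different edges. In the other kind of bead, $Z^1$ and $Z^2$ use the path of length two and $Z^3$ uses the edge. Let $A$ consist of the one or two vertices of $\Lambda$ on the connecting path through $u$. Let $y$ be the restriction of $Z^1\otimes Z^2\otimes Z^3$ at the vertices of $A$, and zero elsewhere.

To see that $y$ is a system, only edges with exactly one end in $A$ need checking. If just one of the three cycles uses such an edge, its slices vanish. Otherwise the edge leads to the middle vertex of a bead. Its only nonzero slice is then the restriction of $Z^3$, which avoids that middle vertex.

The pushforward of $y$ has $\lambda_u=1$ and $\lambda_w=0$. Subtracting a multiple of it, we may assume $\lambda_u=\lambda_w$. Now fix $u$–$w$ paths $Q_i\subseteq\Gamma_i$, and let $Z$ be the cycle $Q_1\cup Q_2$. Subtracting a multiple of the global system $Z^{\otimes3}$ makes both numbers zero.

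*Step 2: splitting the system.*

Let $W_u^i\subseteq W_u$ consist of the flows supported in $\Gamma_i$, so that
$$W_u=W_u^1\oplus\mathbb Z\,Z|_u\oplus W_u^2.\tag{3}$$
Elements of $W_u^1$ extend to circulations on $\Gamma_1-w$, since $\Gamma_1-u-w$ is connected and $\Gamma_1$ has no edge $uw$. Elements of $W_u^2$ extend to circulations on $\Gamma_2$, since $\Gamma_2-u$ is connected. The same holds with $u$ and $w$ exchanged.

Form $\Gamma_1^+$ by adding a new edge $uw$ to $\Gamma_1$. Form $\Gamma_2^+$ by adding a new path $umw$ to $\Gamma_2$. Both have no cut vertex and fewer edges than $\Gamma$. They embed in $\Gamma$ using $Q_2$ and $Q_1$ respectively.

Project flows from $\Gamma$ to $\Gamma_i^+$ by keeping their values on $\Gamma_i$ and putting the net flow on the new edge or path. Let $z^i$ be the projection of $z$, with $z^2_m=0$.

Each $z^i$ is a system. For an old edge, project the given circulations. For a new edge, the slices at $u$ and $w$ lie in $W_u^i$ and $W_w^i$, because $\lambda_u=\lambda_w=0$. In $\Gamma_1^+$, add an extension avoiding $w$ to an extension avoiding $u$. In $\Gamma_2^+$, an extension in $\Gamma_2$ avoids $m$, as required.

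By induction, the pushforwards of $z^1$ and $z^2$ have the desired form. Subtract them from $z$. The remainder vanishes outside $\{u,w\}$. By (3) and $\lambda_u=0$, its value at $u$ is a sum of pure tensors having one factor in $W_u^1$ and another in $W_u^2$.

Extend these two factors to $\Gamma_1-w$ and $\Gamma_2$, and extend the third arbitrarily. The two subgraphs share only $u$, so the resulting global system vanishes at all other vertices. The same argument applies at $w$. Hence the remainder is global.

**Case 3: neither case applies.**

Then every pair has a branch with at least three edges that contains all edges of $\Gamma$ but at most one. So $\Gamma$ is simple and 3-connected.

Each edge $e$ lies on two cycles $Z,Z'$ with no other common edge. Subtracting multiples of the global systems $Z\otimes Z\otimes Z'$, we may assume $z_v(e,e,e)=0$ for all $v$ and $e$.

Fix $v$, orient its edges outward, and fix $e_0\in\delta(v)$. Expand $z_v$ in the basis
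$$(e-e_0)\otimes(f-e_0)\otimes(g-e_0),\qquad e,f,g\ne e_0.$$
Constant triples have coefficient zero, and the coefficients sum to $-z_v(e_0,e_0,e_0)=0$.

Any two nonconstant triples are connected by moves that change one entry while the other two entries are distinct. Indeed, the six nonconstant triples on two letters form a cycle under these moves, and for distinct $e,f,g$ the triple $(e,f,g)$ is adjacent to both $(e,f,f)$ and $(g,f,g)$. So $z_v$ is an integer combination of tensors that, up to the order of the factors, have the form
$$(e-e_0)\otimes(f-e_0)\otimes(g-g'),\qquad e\ne f,\quad e,f,g,g'\ne e_0.$$

Write $\bar e$ for the end of $e$ other than $v$. The graph $\Gamma-v$ is 2-connected. It therefore contains paths from $\bar e_0$ to $\bar e$ and to $\bar f$ that meet only at $\bar e_0$. It also contains a path from $\bar g$ to $\bar g'$ avoiding $\bar e_0$.

These paths extend the three factors to cycles, and $v$ is the only vertex lying on all three. So $z_v$ is the value at $v$ of a global system vanishing elsewhere. Summing over $v$ shows that $z$ is global. ∎

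## 6. Proofs of Theorem A and Corollary B

We return to the core $\Gamma$ of $G$. The letter $\mu$ denotes a 0-cell on whichever labels are not otherwise used. The group $L(\Gamma)$ is closed under multiplication by such cells.

Call a class of $H_2P(\Gamma)$ *good* if it lies in $\varepsilon(\mathcal N)$. Good classes lie in $L(\Gamma)$. We have two sources of them.

- **(G1)** If $\alpha$ and $\beta$ are 1-cycles of $P(\Delta)$ and $P(\Delta')$, for vertex-disjoint subgraphs $\Delta,\Delta'$, then $[\mu\alpha\beta]$ is good. To see this, add the remaining vertices to $\Delta$, absorb $\mu$ into the two factors, and lift both factors using (1).
- **(G2)** If $\iota$ embeds a template $\Lambda$, then the classes in $\iota L(\Lambda)$ are good, by Proposition 2.3 for $\hat\Lambda$.

**Proposition 6.1.** *If $\xi\in L(\Gamma)$ maps to zero in $H_2(\Gamma^n)$, then $\xi$ is good.*

*Proof.* If $\Gamma$ has two vertices, then $\rho_v$ is an isomorphism and $L(\Gamma)=0$. So assume that it has at least three. Then $\Gamma-e$ is connected for every edge $e$. Let $\mathcal H$ be spanned by the classes $[\mu h_e^{ij}h_f^{kl}]$ with $e\ne f$.

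For a 3-chain $b$ with $\partial b\in P(\Gamma)$, let $b_e$ be its part on the cells repeating $e$. A 3-cell repeats at most one edge, and a face repeating $e$ comes only from cells repeating $e$. Hence $\partial b_e\in P(\Gamma)$ and $[\partial b]=\sum_e[\partial b_e]$.

*Step 1: for a triple class $\tau$, the class $\mu\tau$ is independent of $\mu$ modulo $\mathcal H$.*

We may assume $\tau=[\partial b_e]$. The cycle $\partial b_e$ is a combination of chains $h_e^{ij}f_k$ with $f\ne e$. Let $l$ be a fourth label, and let $p$ be a path from $w$ to $w'$ in $\Gamma-e$.

Modulo $P(\Gamma)$, the chain $p_l\,\partial b_e$ is a combination of chains $h_e^{ij}f_kf_l$. Taking boundaries shows that $(w'_l-w_l)\tau$ is a combination of the classes $[h_e^{ij}h_f^{kl}]$. Now move the particles of $\mu$ one at a time.

*Step 2: modulo $\mathcal H$, the class $\xi$ is a sum of classes $\mu\tau$ with $\tau$ a triple class.*

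By hypothesis $\xi=[\partial b]$ for a 3-chain $b$ of $\Gamma^n$. Consider one $b_e$, and choose a cycle $Z$ through $e$. The part of $Z_iZ_jZ_k$ that repeats $e$ has boundary in $P(\Gamma)$. Subtracting multiples of such chains times 0-cells, we remove from $b_e$ all cells containing $e$ three times.

What remains is $\sum_{i<j}e_ie_j\beta_{ij}$, where $\beta_{ij}$ is a 1-chain of $(\Gamma-e)^{n-2}$. Since the boundary lies in $P(\Gamma)$, each $\beta_{ij}$ is a cycle. By the Künneth theorem, it is a boundary $\partial\gamma$ plus a sum of terms $\mu Z'_k$, with $Z'$ a circulation on $\Gamma-e$.

Each $h_e^{ij}Z'_k=\partial(e_ie_jZ'_k)$ represents a triple class. In $h_e^{ij}\partial\gamma$, the cells of $\gamma$ with distinct edges contribute boundaries in $P(\Gamma)$. The other cells contribute elements of $\mathcal H$.

*Step 3: reduction to $\mathcal H\cap L(\Gamma)$.*

By Steps 1 and 2,
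$$\xi=\sum_{|I|=3}\mu_I\tau_I+\eta,\qquad\eta\in\mathcal H,$$
where $\tau_I$ is a triple class on the labels $I$. The projection $\Gamma^n\to\Gamma^I$ preserves $P$ and commutes with $\rho$. It kills $\mathcal H$ and the terms indexed by $I'\ne I$. Hence $\tau_I\in L(\Gamma)$.

Decompose $\tau_I$ by Proposition 5.1. A summand of kind (i), multiplied by $\mu_I$, is good by (G1). For a summand of kind (ii), use Step 1 to move the particles of $\mu_I$ to a vertex of its template. It is then good by (G2). So we may assume $\xi\in\mathcal H\cap L(\Gamma)$.

*Step 4: the classes in $\mathcal H\cap L(\Gamma)$ are good.*

If $Z,Z'$ are circulations not using $e$, the identity $\partial(Z_kZ'_l)=0$ gives
$$\sum_gZ(g)Z'(g)\,[\mu h_e^{ij}h_g^{kl}]=0.\tag{4}$$

Suppose $f$ is parallel to $e$. Take $Z=Z'$ to consist of $f$ and a path of length at least two between its ends. Then (4) rewrites $[\mu h_e^{ij}h_f^{kl}]$ in terms of non-parallel pairs. Terms in which $e$ and $f$ are disjoint are good by (G1).

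So we may assume $\xi=\sum_v\xi_v$, where in each term of $\xi_v$ the two edges have exactly the vertex $v$ in common. For $w\ne v$, the map $\rho_w$ contracts one of these edges and kills the term. Since $\xi\in L(\Gamma)$, it follows that $\rho_v\xi_v=0$ as well.

Consider a term $[\mu h_e^{ij}h_f^{kl}]$ of $\xi_v$, and a set $D\subseteq\delta(v)$ of at most four edges containing $e$ and $f$. The particles of $\mu$ not at $v$ can be moved within $\Gamma-v$ without changing the class. So the term is the image of a term of the same form in $H_2P(\Lambda_D)$. That term is killed by $\rho_w$ for every vertex $w\neq v$ of $\Lambda_D$.

If $|\delta(v)|\le3$, take $D=\delta(v)$ for all terms. Then $\Theta_D=\Theta_v$, so their sum lies in $L(\Lambda_D)$. Thus $\xi_v$ is good by (G2).

If $|\delta(v)|\ge4$, treat each term separately with $D=\{e,f,g,g'\}$. Apply (4) in $\Theta_D$ with $Z=f-g$ and $Z'=f-g'$. It shows that $\rho_v$ kills the term. So the term lies in $L(\Lambda_D)$, and its image is good by (G2). ∎

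**Proof of Theorem A.** Collapse each $Y_v$ to $v$, apart from small neighbourhoods of the cut points. This gives a map $G\to\Gamma$. The composite
$$H_2(F_nG)\to H_2P(\Gamma)\to H_2(\Gamma^n)=\bigoplus_{i<j}H_1(\Gamma)^{\otimes2}$$
is induced by $F_nG\subset G^n\to\Gamma^n$. Its $(i,j)$-component therefore factors through the projection $\pi_{ij}:H_2(F_nG)\to H_2(F_2G)$.

We first construct the lifts. A Kuratowski or quad graph $X$ is its own core. Place $\kappa$ on the labels $i,j$. Then $\mu\,\varepsilon(\kappa)$ lies in $L(X)$, so it equals $\varepsilon(\kappa^{ij})$ for some class $\kappa^{ij}$. This class has the required projections, because $H_2(F_2X)\to H_1(X)^{\otimes2}$ is injective.

A product of two disjoint cycles in $G$ also has a lift, which is a product class: keep the other particles at points off the two cycles.

Now let $\alpha\in H_2(F_nG)$. By Theorem 0(a), we can subtract classes from families 1 and 2 so that all $\pi_{ij}\alpha$ vanish. Proposition 6.1 then gives $\alpha'\in\mathcal N$ with $\varepsilon\alpha'=\varepsilon\alpha$. By Propositions 2.3 and 4.2, $\alpha-\alpha'\in\mathcal N$. ∎

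**Proof of Corollary B.** By the Künneth theorem and Theorem A, only product classes need attention. By [CL], each factor is a sum of classes on a circle, an H-shaped tree or a star, with the other particles stationary.

For a star with at least five legs, Wawrykow [W] showed that first homology is generated by two-particle classes, with further particles added at the leaves. The two-particle 1-cycles in the complex $\mathrm{Sw}$ of a star are the admissible functions on pairs of legs, with all capacities 1. Lemma 4.1 reduces these to at most four legs.

So the list may be taken to consist of:

- the graphs $\hat\Lambda$;
- $K_5$, $K_{3,3}$ and the four quad graphs;
- the disjoint unions of two graphs, each a circle, an H-shaped tree, $K_{1,3}$ or $K_{1,4}$.

For fixed $n$, at most $n$ isolated points are needed. ∎

## 7. Sharpness and torsion

**The cone $\Theta_6$ cannot be omitted.** Take $G=\Theta_6$ and $n=3$. Family 2 is empty by planarity. There are no nonzero product classes, since each factor would need two particles on a star. Proposition 2.3 and (2) give
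$$H_2(F_3\Theta_6)\cong H_2\mathrm{Ch}([3],[6]).$$
An embedding of any other $\hat\Lambda$ misses an interval in some edge. So the classes it carries correspond to 2-cycles using at most five of the six edges.

Assign to a 2-cycle $y$ the cubic $\sum y(e,f,g)\,t_et_ft_g$. Its monomials are squarefree, and it is killed by $\sum_e\partial/\partial t_e$. In five variables such a cubic is zero, because the inclusion matrix of 2-subsets in 3-subsets of a 5-set is the adjacency matrix of the Petersen graph, which is nonsingular. But the 2-cycle $(e_1-e_2)\otimes(e_3-e_4)\otimes(e_5-e_6)$ has a nonzero cubic.

**The triangle cannot be omitted.** Let $\Lambda$ be the triangle, $G=\hat\Lambda$ and $n=4$. No other graph from families 2 or 3 embeds in $G$. Since $G$ has three essential vertices, one factor of any nonzero product class moves particles only on a star. So product classes lie in $\Pi$, and it suffices to show that $L(\Lambda)\ne0$.

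Let $e,f,g$ be the cyclically oriented edges, with boundaries $a,b,c$. Consider the cycle
$$\eta=\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\,h_e^{\sigma1,\sigma2}h_f^{\sigma3,\sigma4}=4\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\,a_{\sigma1}e_{\sigma2}b_{\sigma3}f_{\sigma4}.$$
Each $\rho_v$ sends $a$ and $b$ to multiples of one 0-chain, so it kills $\eta$.

Choose an alternating form $\omega$ on 0-chains with $\omega(a,b)=1$. Define a functional on 2-cells, for edges $e',e''$ and vertices $u,w$, by
$$\psi(e'_ie''_ju_kw_l)=\operatorname{sgn}(ijkl)\,\omega(u,w).$$
Then $\psi(\partial(e_if_jg_kw_l))=\pm\omega(a+b+c,w)=0$, whereas $\psi(\eta)=\pm96$. So $[\eta]$ is a nonzero element of $L(\Lambda)$.

**Proof of Theorem D.** Let $X\subset\Theta_d^{\,n}$ consist of the tuples in which no edge midpoint occurs twice. Every cube with a repeated edge has its centre outside $X$. Radial projection from the centre preserves the set of coordinates lying at midpoints. Applying it to these cubes in order of decreasing dimension deformation retracts $X$ onto the subcomplex of cells with no repeated edge. So $H_*(X)=H_*P(\Theta_d)$.

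The graph $K_{2n,d}$ consists of $n$ copies of $\Theta_d$ glued at their $d$ midpoints. Placing the $i$-th coordinate in the $i$-th copy defines a map $X\to F_nK_{2n,d}$. Folding the copies together defines a map $F_nK_{2n,d}\to X$, because each midpoint has a single preimage. The composite is the identity of $X$.

By (2), $\tilde H_{k-1}\mathrm{Ch}([n],[d])$ is therefore a direct summand of $H_k(F_nK_{2n,d})$. Finally, $H_2\mathrm{Ch}([5],[5])\cong\mathbb Z/3$; see [SW]. ∎
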